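\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\score}{\operatorname{sc}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cube}[1]{\{\pm1\}^{#1}}
\newcommand{\QII}{\mathcal{Q}^{\parallel}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\GHR}{\mathit{GHR}}
\newcommand{\OHR}{\mathit{OHR}}
\newcommand{\CTR}{\mathit{CTR}}

\title{The full gap between bare quantum simultaneity\\ and classical interactivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two total bipartite relations on $n$-bit inputs are shown to require $\Omega(n)$ bits of classical two-way communication. The first has a quantum simultaneous-messages protocol of cost $O(\log n)$ without shared resources, so the gap is optimal. The second has such a protocol of cost $O(\log^2 n)$, and its answers can be checked by reading $O(\log^2 n)$ input bits.
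\end{abstract}

\section{Introduction}

Two distant laboratories each prepare a few qubits and send them to a third place, where the qubits are measured together. The laboratories share nothing and never talk. This is a very modest use of quantum mechanics, yet a classical imitation of it may require a long conversation between them. The length of that conversation is a measure of how far the experiment is from classical physics, and communication complexity lets us determine it without unproven assumptions.

The following notions will be used.
\begin{itemize}
\item Alice holds $x$ and Bob holds $y$, of $n$ bits each. A \emph{relation} specifies the answers that are valid for $(x,y)$. It is \emph{total} if every input pair has a valid answer.
\item In a \emph{two-way} protocol the players converse freely. In a \emph{one-way} protocol only Alice speaks. In \emph{simultaneous message passing (SMP)} each player sends one message to a referee, who has no input and must answer.
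\item Quantum SMP is \emph{bare} if the players share neither randomness nor entanglement.
\item A relation is \emph{verifiable} if a proposed answer can be checked with poly-logarithmic classical communication.
\end{itemize}

Here are the earlier separations closest to ours, all expressed in terms of the input length $n$.
\begin{itemize}
\item In 1999 Raz~\cite{R99} separated quantum from classical two-way communication exponentially. In 2010 Klartag and Regev~\cite{KR11} did so with one quantum message. Their lower bound of $\Omega(n^{1/3})$, where $n$ is the dimension, was recently raised to the tight $\Omega(\sqrt n)$ by Wang~\cite{W26}.
\item In 2001 quantum fingerprinting~\cite{BCWW01} separated bare quantum SMP from bare classical SMP. In 2004 Hidden Matching~\cite{BJK04} separated it from classical one-way communication.
\item In 2016 Montanaro~\cite{M19} gave a \emph{sampling} task that takes one message of $O(\log n)$ qubits, but $\Omega(n)$ bits of interaction.
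\item In 2019 Gavinsky~\cite{G19} showed that the \emph{Gap Hamming Relation} ($\GHR$) takes $O(\log n)$ qubits in bare SMP, but $\Omega(n^{1/3})$ bits of interaction.
\item In 2024 G\"o\"os, Gur, Jain and Li~\cite{GGJL25}, building on Yamakawa and Zhandry~\cite{YZ24}, gave a \emph{verifiable} total relation with a poly-logarithmic bare SMP protocol and two-way complexity $2^{(\log n)^{\Omega(1)}}$.
\item In 2026 exponential separations for total \emph{functions} were found~\cite{G26,L26}. Their quantum protocols are interactive.
\item Also in 2026, Anselm, Ding, Gilboa and Grewal~\cite{ADGG26} gave a total relation with a \emph{one-way} protocol of $O(\log n)$ qubits and two-way complexity $\Omega(n)$. For a verifiable variant they proved $\Omega(n)$ against one-way protocols. That variant is easy for two-way protocols.
\end{itemize}

Two questions remain after these works. The first is asked explicitly in~\cite{ADGG26}.
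\begin{itemize}
\item Can $O(\log n)$ qubits, sent \emph{simultaneously}, be worth $\Omega(n)$ bits of interaction for a total relation?
\item Can a \emph{verifiable} total relation be easy for quantum players and still need $\Omega(n)$ bits of interaction?
\end{itemize}

We answer both positively. The \emph{Oscillating Hamming Relation} ($\OHR$) is explicit and total. It has a bare quantum SMP protocol of cost $O(\log n)$, and its classical two-way complexity is $\Omega(n)$ (Corollary~\ref{c:main1}). This improves the $\Omega(n^{1/3})$ of~\cite{G19} to the largest possible order. It also obtains the gap of~\cite{ADGG26} in a weaker quantum model.

The \emph{Common Test Relation} ($\CTR$) is total, and each player can check an answer by reading $O(\log^2 n)$ of his or her own bits. It has a bare quantum SMP protocol of cost $O(\log^2 n)$, and its classical two-way complexity is again $\Omega(n)$ (Corollary~\ref{c:main2}). This improves the lower bound of~\cite{GGJL25} to linear. Unlike their relation, $\CTR$ is obtained by the probabilistic method.

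Several ingredients come from earlier work. The protocol for $\OHR$ is that of~\cite{G19}, with XOR-shifts in place of cyclic ones. From~\cite{ADGG26} we take three ideas: penalising large inner products as well as small ones, judging an answer against the quantum statistics of the given input, and achieving verifiability by looking at small parts of the input. Anti-concentration of inner products in large rectangles goes back to Chakrabarti and Regev~\cite{CR12}, and Rao and Yehudayoff~\cite{RY22} studied it through the characteristic function. Here a bound with sharp constants is derived from Beckner's inequality~\cite{B75}. The last step of the lower bound for $\CTR$ adapts the ``dangerous codewords'' argument of~\cite{GGJL25}.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and $\log$ is to base $2$. Entropy $H$ is measured in nats. Bit strings are vectors of signs, so $\ip ab$ is the real inner product, and the Hamming distance between $a,b\in\cube m$ is $(m-\ip ab)/2$.

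The uniform measure on a Boolean cube is denoted by $\mu$. Norms $\|f\|_p$ and densities are taken with respect to $\mu$, and so are expectations unless another distribution is indicated. For $S\subseteq[N]$ let $x_S=\prod_{u\in S}x_u$ and $\hat f(S)=\E[f(X)X_S]$. For $a\in\cube m$, the \emph{fingerprint} of $a$ is the state
\[
\ket{\psi_a}=\frac1{\sqrt m}\sum_u a_u\ket u .
\]
The parameters $m$ and $n$ below are powers of $2$ and are assumed to exceed a sufficiently large absolute constant.

\section{Communication complexity}

The model $\QII$ is bare quantum SMP. Its cost is the total number of qubits sent, and the referee may apply any measurement. The model $\R$ is classical two-way communication with public coins. One of the players, say Bob, produces the answer and is not charged for its length. We use the standard fact that the inputs reaching a node of a deterministic protocol form a rectangle~\cite{KN97}.

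Our quantum protocols succeed with high probability on every input. Our classical lower bounds hold for uniformly random inputs, so it suffices to prove them for deterministic protocols.

\subsection{Two variations of the Gap Hamming Relation}

In $\GHR$ the players look for transformations of $x$, from a fixed small family, that make its inner product with $y$ large in absolute value. We replace this threshold by an oscillating \emph{score}:
\[
\score(a,b)=-\cos\Bigl(\frac{2\ip ab}{\sqrt m}\Bigr),\qquad a,b\in\cube m .
\]

Index the coordinates of $\cube m$ by $\mathbb F_2^{\log m}$. For each of the $m^2$ pairs $\omega=(z,s)$ with $z,s\in\mathbb F_2^{\log m}$, define a bijection $P_\omega$ of $\cube m$ by
\[
(P_\omega a)_{u\oplus z}=(-1)^{s\cdot u}a_u .
\]
Put
\[
\nu_{a,b}(\omega)=\frac{\ip{P_\omega a}{b}^2}{m^3},
\qquad
\beta(a,b)=\sum_\omega \nu_{a,b}(\omega)\,\score(P_\omega a,b).
\]
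We will see in Section~\ref{s:quantum} that $\nu_{a,b}$ is a probability distribution. In particular $\beta(a,b)\in[-1,1]$.

\begin{definition}[Oscillating Hamming Relation]
Let $t\ge1$ and $n=tm$. The inputs of $\OHR_{m,t}$ are $x=(x^1,\dots,x^t)$ and $y=(y^1,\dots,y^t)$, with blocks in $\cube m$. An answer is an array $(\omega_{h,k})_{h\in[\ell],\,k\in[t]}$ with any number of rows $1\le\ell\le\log m$. Its \emph{mean score} is
\[
\frac1{\ell t}\sum_{h,k}\score(P_{\omega_{h,k}}x^k,\,y^k).
\]
The answer is valid if its mean score is at least $\frac1t\sum_k\beta(x^k,y^k)-\frac1{20}$.
\end{definition}

The relation is total, since a transformation of highest score can be chosen in every block.

The second relation is built from the same score. Its parameters, as functions of $n$, are
\begin{equation}\label{e:par}
\delta=\tfrac1{5000},\qquad t=\lceil 10^4\ln n\rceil,\qquad d=n^t,\qquad M=d^{11},\qquad r=\lfloor\delta n/t\rfloor,
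\end{equation}
and $m$ is the least power of $2$ with $m\ge1000\,\delta^{-2}\ln n$. No attempt is made to optimise constants.

Index the coordinates of $x\in\cube n$ by $[m]\times[n/m]$. A \emph{probe} is a pair $v=(\pi,\sigma)$ with $\pi\in[n/m]^m$ and $\sigma\in\cube m$. It reads $x|_\pi=(x_{1,\pi_1},\dots,x_{m,\pi_m})$ and gives the score $\score(x,v)=\score(x|_\pi,\sigma)$. A \emph{test} is a sequence of $t$ probes. A string \emph{passes} a test if the average of its $t$ scores is at least $1/4$.

\begin{definition}[Common Test Relation]
Let $L=((T_j,T'_j))_{j\in[M]}$ be a fixed list of pairs of tests. The inputs of $\CTR_L$ are $x,y\in\cube n$. An answer $j\in[M]$ is valid if $x$ passes $T_j$ and $y$ passes $T'_j$.
\end{definition}

An answer has $O(\log^2n)$ bits, and its validity depends on at most $tm=O(\log^2 n)$ bits of each input. A \emph{random list} is one whose $2Mt$ probes are independent and uniform. We will show that a random list gives a total relation with high probability.

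\subsubsection*{Intuition behind the problems}

For uniformly random inputs, $Z=\ip ab/\sqrt m$ is nearly a standard Gaussian. A quantum measurement of fingerprints reweights its distribution by $Z^2$. A short classical conversation can shift $Z$, but it should leave almost a full unit of Gaussian noise around the shifted value.

A threshold does not tell these two effects apart, since a large shift passes it. The cosine does. Unit Gaussian noise keeps $|\E\cos 2Z|$ below $e^{-2}$, whatever the shift, while reweighting by $Z^2$ makes the expected score $3e^{-2}$.

In $\CTR$ each player alone can easily find tests that his or her input passes. The difficulty is to find two such tests that are paired in $L$. The list is long enough to support a quantum measurement. However, a short conversation can make only polynomially many of its tests likely to be passed.

\section{Solving $\OHR$ and $\CTR$ with simultaneous quantum messages}\label{s:quantum}

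We begin by computing the effect of the reweighting.

\begin{lemma}\label{l:bias}
Fix $a\in\cube m$, let $Y\in\cube m$ be uniform, and let $Z=\ip aY/\sqrt m$. Then $\E Z^2=1$ and
\[
\E\bigl[Z^2\score(a,Y)\bigr]=3e^{-2}+o(1)\ge\tfrac25 .
\]
\end{lemma}

\begin{proof}
The first claim is immediate. For the second, differentiate $\E\cos(\theta Z)=\cos^m(\theta/\sqrt m)$ twice at $\theta=2$. With $\varphi=2/\sqrt m$ this gives
\[
-\E[Z^2\cos 2Z]=\cos^{m-2}\!\varphi\cdot(m\sin^2\varphi-1),
\]
which tends to $3e^{-2}>0.406$.
\end{proof}

\paragraph{A protocol for $\OHR$.}
For every $k\in[t]$, Alice sends $\ell$ copies of $\ket{\psi_{x^k}}$ and Bob sends $\ell$ copies of $\ket{\psi_{y^k}}$. The referee measures each pair of copies in the \emph{Bell basis}
\[
\ket{e_{z,s}}=\frac1{\sqrt m}\sum_u(-1)^{s\cdot u}\ket u\ket{u\oplus z}
\]
and outputs the array of outcomes. A layer of CNOT gates followed by a layer of Hadamard gates maps $\ket{e_{z,s}}$ to $\ket s\ket z$. So the basis is orthonormal, and the measurement has depth two.

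\paragraph{Correctness.}
The amplitude of $\ket{e_\omega}$ in $\ket{\psi_a}\ket{\psi_b}$ is
\[
m^{-3/2}\sum_u(-1)^{s\cdot u}a_ub_{u\oplus z}=m^{-3/2}\ip{P_\omega a}b .
\]
Hence the outcome has distribution $\nu_{a,b}$. For fixed inputs, the $\ell t$ scores are independent and lie in $[-1,1]$. Their average has expectation $\frac1t\sum_k\beta(x^k,y^k)$. Hoeffding's inequality (Fact~\ref{f:hoeff}) now gives the following.

\begin{corollary}\label{c:q1}
For every $1\le\ell\le\log m$, the relation $\OHR_{m,t}$ has a $\QII$-protocol of cost $2\ell t\log m$ whose error on every input is at most $e^{-\ell t/800}$.
\end{corollary}

\paragraph{A protocol for $\CTR$.}
Alice sends $\ket{\psi_x}^{\otimes t}$ and Bob sends $\ket{\psi_y}^{\otimes t}$. Their joint state $\ket{\Psi_{x,y}}$ has dimension $d^2$. With a probe $v=(\pi,\sigma)$ associate the unnormalised vector
\[
\ket v=\sqrt{n/m}\,\sum_{u\in[m]}\sigma_u\ket{u,\pi_u}.
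\]
Let $\ket{\chi_j}$ be the tensor product of the vectors of the $2t$ probes in $T_j$ and $T'_j$, in this order. The referee applies the measurement with operators
\[
E_j=\frac{\ket{\chi_j}\bra{\chi_j}}{(1+1/d)M}\quad(j\in[M]),\qquad E_0=I-\sum_{j\in[M]}E_j .
\]
He outputs $j$, or an arbitrary answer if the outcome is $0$. Random subsampling of a measurement is a standard device; see, e.g.,~\cite{AL16}.

\begin{theorem}\label{t:q2}
With probability $1-o(1)$ over a random list $L$, the operators above form a measurement and the protocol solves $\CTR_L$ with error at most $1/n$ on every input. In that case $\CTR_L$ is total. The cost is $2t\log n=O(\log^2n)$.
\end{theorem}

\begin{proof}
Every probe satisfies $\langle v|v\rangle=n$, and a random probe satisfies $\E\ket v\bra v=I$. Therefore $\langle\chi_j|\chi_j\rangle=d^2$ and $\E\ket{\chi_j}\bra{\chi_j}=I$.

The entries of $\ket{\chi_j}\bra{\chi_j}$ lie in $[-d^2,d^2]$. By Fact~\ref{f:hoeff}, a given entry of $\frac1M\sum_j\ket{\chi_j}\bra{\chi_j}-I$ exceeds $d^{-3}$ in absolute value with probability at most $2e^{-M/(2d^{10})}=2e^{-d/2}$. There are $d^4$ entries, so with probability $1-o(1)$ none does. The matrix then has operator norm at most $1/d$, and $E_0$ is positive semidefinite.

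Now fix $x$ and $y$, and let
\[
W_j=\mathbf 1[j\text{ is valid for }(x,y)]\cdot\langle\chi_j|\Psi_{x,y}\rangle^2\in[0,d^2].
\]
For a random probe, $\langle v|\psi_x\rangle=\ip{x|_\pi}\sigma/\sqrt m$ is distributed as $Z$ in Lemma~\ref{l:bias}. Reweight the distribution of a random test by the density $\prod_{k}\langle v_k|\psi_x\rangle^2$, where $v_1,\dots,v_t$ are its probes. The $t$ scores of $x$ remain independent, and each now has expectation at least $2/5$. So under this distribution $x$ fails the test with probability at most $e^{-(0.15)^2t/2}\le n^{-100}$. The same holds for $y$. As $T_j$ and $T_j'$ are independent,
\[
\E W_j\ge1-2n^{-100}.
\]
By Fact~\ref{f:hoeff}, $\frac1M\sum_jW_j\ge1-2n^{-100}-1/d$ except with probability $e^{-2d^5}$. A union bound makes this true for all $4^n$ input pairs at once, with probability $1-o(1)$. The protocol then succeeds on each of them with probability at least
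\[
\frac{1-2n^{-100}-1/d}{1+1/d}\ge1-\frac1n. \qedhere
\]
\end{proof}

\section{Concentration bounds}

Two known inequalities are used.

\begin{fact}[Hoeffding~\cite{H63}]\label{f:hoeff}
Let $X_1,\dots,X_N$ be independent, each with values in an interval of length $b$, and let $\varepsilon\ge0$. Their average exceeds its expectation by at least $\varepsilon$ with probability at most $e^{-2N\varepsilon^2/b^2}$. The same bound holds for the lower tail. Moreover, every random variable $X\in[-1,1]$ satisfies $\E e^{\lambda X}\le e^{\lambda\E X+\lambda^2/2}$ for all real $\lambda$.
\end{fact}

The second is Beckner's two-point inequality in its tensorised form, that is, hypercontractivity with an imaginary noise rate.

\begin{fact}[Beckner~\cite{B75}]\label{f:beck}
Let $1<p\le2$, $\frac1p+\frac1{p'}=1$ and $\rho=\sqrt{p-1}$. For $f:\cube N\to\mathbb C$ put $(Uf)(x)=\sum_S(i\rho)^{|S|}\hat f(S)\,x_S$. Then $\|Uf\|_{p'}\le\|f\|_p$.
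\end{fact}

Real hypercontractivity from $L^p$ to $L^{p'}$ allows only the rate $p-1$. The square root in Fact~\ref{f:beck} is what makes our lower bounds linear.

\begin{lemma}\label{l:char}
Let $\varphi=2/\sqrt m$. Let $f,g:\cube N\to[0,\infty)$ satisfy $\E f\le1$, $\E g\le1$, $f\le e^{\alpha}$ and $g\le e^{\alpha'}$, where $\alpha,\alpha'\ge0$. If $\epsilon\in\{-1,0,1\}^N$ has $w$ non-zero entries, then for independent uniform $X$ and $Y$,
\[
\Bigl|\E\Bigl[f(X)\,g(Y)\exp\Bigl(i\varphi\sum_u\epsilon_uX_uY_u\Bigr)\Bigr]\Bigr|
\le\exp\Bigl(\frac{-2w+4(\alpha+\alpha')}m\Bigr).
\]
\end{lemma}

\begin{proof}
Put $\rho=\tan\varphi$ and $p=1+\rho^2$. Then $p\le2$, as $\varphi\le\pi/4$, and $1-1/p=\sin^2\varphi\le4/m$. For $\xi=\pm1$ we have $e^{i\varphi\xi}=\cos\varphi\cdot(1+i\rho\xi)$. Multiplying these identities over the support of $\epsilon$ shows that the expectation equals
\[
\cos^w\!\varphi\sum_S(i\rho)^{|S|}\epsilon_S\hat f(S)\hat g(S)
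=\cos^w\!\varphi\cdot\E\bigl[g\cdot U\tilde f\bigr],
\]
where $\epsilon_S=\prod_{u\in S}\epsilon_u$ and $\tilde f(x)=\sum_S\epsilon_S\hat f(S)x_S$.

The function $\tilde f$ is obtained from $f$ by negating some variables and averaging over others, so $\|\tilde f\|_p\le\|f\|_p$. H\"older's inequality and Fact~\ref{f:beck} give
\[
|\E[g\cdot U\tilde f]|\le\|g\|_p\|U\tilde f\|_{p'}\le\|g\|_p\|f\|_p .
\]
Since $\E f^p\le e^{\alpha(p-1)}$, we have $\|f\|_p\le e^{4\alpha/m}$, and similarly $\|g\|_p\le e^{4\alpha'/m}$. Finally, $\cos\varphi\le e^{-\varphi^2/2}=e^{-2/m}$.
\end{proof}

Next we show that a source of high entropy rarely scores well on a random probe. The first step of the proof is entropy sampling in the manner of Nisan and Zuckerman~\cite{NZ96}.

\begin{lemma}\label{l:probe}
Take the parameters of $\CTR$. Let $X\in\cube n$ have a density $f\le e^{\delta n}$. Then a random probe $v$ satisfies
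\[
\Pr_v\Bigl[\E_{X}\score(X,v)>\tfrac15\Bigr]\le e^{-\delta^2m}.
\]
\end{lemma}

\begin{proof}
Order $[m]\times[n/m]$ lexicographically, and put
\[
w_{u,l}=\ln2-H(X_{u,l}\mid\text{all preceding coordinates})\in[0,1].
\]
By the chain rule, $\sum_{u,l} w_{u,l}=\E[f\ln f]\le\delta n$. Conditioning on fewer coordinates does not decrease entropy, so for every $\pi$,
\[
D_\pi:=m\ln2-H(X|_\pi)\le\sum_{u\in[m]}w_{u,\pi_u}.
\]
For random $\pi$ the terms on the right are independent, and their sum has expectation at most $\delta m$. By Fact~\ref{f:hoeff}, $D_\pi\le2\delta m$ except with probability $e^{-2\delta^2m}$.

Fix a $\pi$ with $D_\pi\le2\delta m$. Let $f_\pi$ be the density of $X|_\pi$ on $\cube m$, so that $\E[f_\pi\ln f_\pi]=D_\pi$. Since $\xi\ln\xi\ge-1/e$ for $\xi\ge0$, we have $\E[f_\pi\max(\ln f_\pi,0)]\le D_\pi+1/e$. By Markov's inequality,
\[
\Pr\bigl[f_\pi(X|_\pi)>e^{m/100}\bigr]\le\frac{2\delta m+1/e}{m/100}\le\frac1{20}.
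\]

Let $B$ be the set of $\sigma\in\cube m$ with $\E_X\score(X|_\pi,\sigma)>1/5$, and suppose that $\mu(B)\ge e^{-m/100}$. Apply Lemma~\ref{l:char}, with $N=w=m$ and $\epsilon=(1,\dots,1)$, to the functions $f_\pi\cdot\mathbf 1[f_\pi\le e^{m/100}]$ and $\mathbf 1_B/\mu(B)$. The discarded part of $f_\pi$ has mass at most $1/20$. Hence, for uniform $\sigma\in B$,
\[
\E_{\sigma,X}\score(X|_\pi,\sigma)\le e^{-1.92}+\tfrac1{20}<\tfrac15,
\]
contrary to the definition of $B$. So $\mu(B)<e^{-m/100}$. The probability in the statement is therefore at most $e^{-2\delta^2m}+e^{-m/100}\le e^{-\delta^2m}$.
\end{proof}

\section{The $\R$-complexity of $\OHR$ and $\CTR$: lower bounds}

\subsection{Scores in large rectangles}

For $\OHR$ we show that no fixed answer scores well on a large rectangle.

\begin{lemma}\label{l:rect}
Fix an answer to $\OHR_{m,t}$ and a non-empty rectangle $R=A\times B$. For $(X,Y)$ uniform in $R$, the mean score of the answer is at least $1/4$ with probability at most $e^{-t/160}\mu(R)^{-4/m}$.
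\end{lemma}

\begin{proof}
All expectations in this proof are over $R$. Let $S_k=\frac1\ell\sum_h\score(P_{\omega_{h,k}}X^k,Y^k)\in[-1,1]$, and let $K\subseteq[t]$. Write each cosine as the average of two exponentials. Up to sign, $\prod_{k\in K}S_k$ is then an average of terms
\[
\exp\Bigl(i\varphi\sum_{k\in K}\pm\ip{P_{\omega_k}X^k}{Y^k}\Bigr),\qquad\varphi=2/\sqrt m,
\]
each with fixed signs and fixed transformations $\omega_k$. Applying these transformations to the blocks in $K$ maps $A$ onto a set $A'$ of the same measure. Lemma~\ref{l:char}, with $f=\mathbf 1_{A'}/\mu(A)$, $g=\mathbf 1_B/\mu(B)$ and $w=|K|m$, bounds the expectation of each term. Thus
\begin{equation}\label{e:prod}
\Bigl|\E\prod_{k\in K}S_k\Bigr|\le e^{-2|K|}\mu(R)^{-4/m}.
\end{equation}

Let $\lambda=\frac14-e^{-2}>0$. By convexity, $e^{\lambda S_k}\le\cosh\lambda+S_k\sinh\lambda$. Expanding the product and using~\eqref{e:prod},
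\[
\E e^{\lambda\sum_kS_k}\le(\cosh\lambda+e^{-2}\sinh\lambda)^t\mu(R)^{-4/m}
\le e^{t(\lambda e^{-2}+\lambda^2/2)}\mu(R)^{-4/m}.
\]
The last step is Fact~\ref{f:hoeff} for a random sign with expectation $e^{-2}$. Markov's inequality gives
\[
\Pr\Bigl[\sum_kS_k\ge t/4\Bigr]\le e^{-t\lambda^2/2}\mu(R)^{-4/m},
\]
and $\lambda^2/2>1/160$.
\end{proof}

\begin{theorem}\label{t:r1}
For every $t\ge1$, an $\R$-protocol of cost at most $n/2500$ solves $\OHR_{m,t}$ on uniformly random inputs with probability at most $2e^{-t/200}$.
\end{theorem}

\begin{proof}
Fix a deterministic protocol of cost $c\le tm/2500$. There are at most $2m^{2t\log m}$ possible answers. Splitting each leaf according to Bob's answer partitions the inputs into $N\le2^{c+3t\log^2m}$ rectangles, each carrying one answer. By concavity,
\begin{equation}\label{e:part}
\sum_R\mu(R)^{1-4/m}\le N^{4/m}.
\end{equation}
For large $m$ we have $N^{4/m}\le e^{t/800}$, because $4\ln2/2500<1/800$. By Lemma~\ref{l:rect}, the protocol's answer has mean score at least $1/4$ with probability at most $e^{-t/160+t/800}=e^{-t/200}$.

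Now consider the benchmark. For each $\omega$, the pair $(P_\omega X^k,Y^k)$ is uniform. So Lemma~\ref{l:bias} gives
\[
\E\beta(X^k,Y^k)=3e^{-2}+o(1)\ge\tfrac25 .
\]
The blocks are independent. By Fact~\ref{f:hoeff}, $\frac1t\sum_k\beta(X^k,Y^k)\ge3/10$ except with probability $e^{-t/200}$. Whenever this inequality holds, a valid answer must have mean score at least $1/4$. The theorem follows by adding the two probabilities.
\end{proof}

For a single Bell measurement, the same argument comes within a factor of $4$ of the trivial protocol.

\begin{corollary}\label{c:bell}
Suppose that an $\R$-protocol, given any $a,b\in\cube m$, outputs a sample whose distribution is within total variation distance $1/15$ of $\nu_{a,b}$. Then its cost is at least $m/4$.
\end{corollary}

\begin{proof}
On uniform inputs the expected score of the sample is at least $3e^{-2}-2/15-o(1)$. If the cost is $c$, every fixing of the coins gives at most $2^cm^2$ rectangles, each carrying one output. By~\eqref{e:prod} with $t=\ell=|K|=1$ and by~\eqref{e:part}, the expected score is at most $e^{-2}(2^cm^2)^{4/m}$. Since $3-2e^2/15>2.01$, it follows that $c\ge m/4$ for large $m$.
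\end{proof}

\subsection{Large sets favour few tests}

Every answer to $\CTR$ is valid on a rectangle, and totality forces some of these rectangles to be large. So the preceding method does not apply. Instead we bound the number of tests that a large set of strings can be likely to pass. The parameters are now those of~\eqref{e:par}.

Let $G_j$ be the set of strings that pass $T_j$. Call the sequence $(T_j)_{j\in[M]}$ \emph{spread} if
\begin{equation}\label{e:spread}
\mu\Bigl(\bigcap_{j\in J}G_j\Bigr)\le e^{-|J|t/1250}\qquad\text{for all }J\subseteq[M]\text{ with }1\le|J|\le r.
\end{equation}

\begin{lemma}\label{l:spread}
A sequence of $M$ independent random tests is spread with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Fix $J$. Let $v_1,\dots,v_N$ be the probes of its tests, where $N=|J|t\le\delta n$. With $\lambda=1/25$, define for $0\le k\le N$
\[
F_k(x)=\exp\Bigl(\lambda\sum_{l\le k}\score(x,v_l)\Bigr),\qquad f_k=F_k/\E F_k,
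\]
where the expectation is over uniform $x$. The density $f_k$ depends only on $v_1,\dots,v_k$, and $f_k\le e^{2\lambda k}\le e^{\delta n}$.

Call step $k$ \emph{exceptional} if $\E_{X\sim f_{k-1}}\score(X,v_k)>1/5$. By Lemma~\ref{l:probe}, this has probability at most $e^{-\delta^2m}$, whatever the earlier probes are. So the probability that at least $N/80$ steps are exceptional is at most
\[
2^Ne^{-\delta^2mN/80}\le(2n^{-12.5})^{|J|t}.
\]
There are at most $M^{|J|}=n^{11|J|t}$ sets of each size $|J|$. Hence, with probability $1-o(1)$, every $J$ has fewer than $|J|t/80$ exceptional steps.

Assume this, and return to the fixed $J$. By Fact~\ref{f:hoeff},
\[
\frac{\E F_k}{\E F_{k-1}}=\E_{X\sim f_{k-1}}e^{\lambda\score(X,v_k)}
\le\exp\Bigl(\lambda\E_{X\sim f_{k-1}}\score(X,v_k)+\frac{\lambda^2}2\Bigr).
\]
The $N$ expected scores sum to at most $N(\frac15+\frac45\cdot\frac1{80})=0.21N$. Thus $\E F_N\le e^{N(0.21\lambda+\lambda^2/2)}$. A string that passes all tests in $J$ has $F_N\ge e^{\lambda N/4}$. By Markov's inequality, such strings have measure at most $e^{N(-0.04\lambda+\lambda^2/2)}=e^{-N/1250}$.
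\end{proof}

Put $\eta=2e^{-t/2500}\le2n^{-4}$. For a non-empty $A\subseteq\cube n$ let $p_A(j)=\mu(A\cap G_j)/\mu(A)$.

\begin{lemma}\label{l:few}
If the tests are spread and $\mu(A)>e^{-rt/2500}$, then
\[
\sum_{j:\;p_A(j)\ge\eta}p_A(j)<2r .
\]
\end{lemma}

\begin{proof}
Let $J=\{j:p_A(j)\ge\eta\}$, and suppose that the sum, which we denote by $\Sigma$, is at least $2r$. Let $C(x)$ count the tests in $J$ that $x$ passes. The average of $C$ over $A$ is $\Sigma\ge\eta|J|$.

The falling factorial $C(C-1)\cdots(C-r+1)$ is at least $\max(C-r,0)^r$, which is a convex function of $C$. By Jensen's inequality, its average over $A$ is at least
\[
(\Sigma-r)^r\ge(\Sigma/2)^r\ge(\eta|J|/2)^r .
\]
The falling factorial also counts the ordered $r$-tuples of distinct indices in $J$ whose tests are all passed. By~\eqref{e:spread}, its average over the whole cube is at most $|J|^re^{-rt/1250}$. Therefore
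\[
\mu(A)\le(2/\eta)^re^{-rt/1250}=e^{-rt/2500},
\]
a contradiction.
\end{proof}

It remains to follow a protocol up to the moment when its final answer first becomes plausible on one player's side. At that moment the answer is still implausible on the other side.

\begin{theorem}\label{t:r2}
Suppose that both $(T_j)$ and $(T'_j)$ are spread. Then an $\R$-protocol of cost at most $10^{-8}n$ solves $\CTR_L$ on uniformly random inputs with probability at most $1/n$.
\end{theorem}

\begin{proof}
Fix a deterministic protocol and let Bob announce the answer. The result is a binary protocol tree whose leaves carry answers. Its depth $c$ satisfies
\[
c\le10^{-8}n+\lceil\log M\rceil\le rt/2500,
\]
since $rt/2500=(8-o(1))\cdot10^{-8}n$. Discard the nodes that no input reaches.

Let $A_z\times B_z$ be the rectangle of a node $z$. Let $p_z(j)$ be the fraction of $A_z$ that passes $T_j$, and let $q_z(j)$ be the fraction of $B_z$ that passes $T'_j$. Conditioned on reaching $z$, the answer $j$ is valid with probability exactly $p_z(j)q_z(j)$.

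Call $z$ \emph{large} if $\mu(A_z\times B_z)>e^{-rt/2500}$. Ancestors of a large node are large. Call $j$ \emph{dangerous} at $z$ if $\max(p_z(j),q_z(j))\ge\eta$. By~\eqref{e:spread} with $|J|=1$, no $j$ is dangerous at the root. For any other node $z$, let $J_z$ be the set of indices that are dangerous at $z$ but not at its parent.

If the protocol succeeds, one of the following events occurs.
\begin{enumerate}
\item The leaf reached is not large. This has probability at most $2^ce^{-rt/2500}\le(2/e)^{rt/2500}$.
\item The leaf's answer is valid but is not dangerous at that leaf. This has probability at most $\eta^2$.
\item The execution visits a large node $z$, other than the root, for which some $j\in J_z$ is valid.
\end{enumerate}

To bound the third event, fix such a node $z$. Suppose that Alice sent the last bit leading to $z$; the other case is symmetric. Then $B_z$ is the same as at the parent. So every $j\in J_z$ has $q_z(j)<\eta$, and hence $p_z(j)\ge\eta$. Also $\mu(A_z)>e^{-rt/2500}$. By Lemma~\ref{l:few},
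\[
\Pr[\text{some }j\in J_z\text{ is valid}\mid z\text{ is visited}]
\le\sum_{j\in J_z}p_z(j)q_z(j)\le2r\eta .
\]
The probabilities of visiting the non-root nodes sum to at most $c$. The third event therefore has probability at most $2rc\eta\le4n^{-2}$. For large $n$ the three bounds add up to less than $1/n$.
\end{proof}

\section{Conclusions}

Let $\OHR=\OHR_{m,512}$. Corollary~\ref{c:q1} with $\ell=\lceil2\ln(1/\varepsilon)\rceil$ and Theorem~\ref{t:r1} give the main result.

\begin{corollary}\label{c:main1}
The relation $\OHR$ is explicit and total. For every constant $\varepsilon\in(0,1)$, it has a $\QII$-protocol of cost $O(\log n)$ with error at most $\varepsilon$ on every input. Every $\R$-protocol of cost at most $n/2500$ solves it on uniformly random inputs with probability below $1/6$. In particular,
\[
\QII(\OHR)\in O(\log n)\qquad\text{and}\qquad\R(\OHR)\in\Omega(n).
\]
\end{corollary}

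Neither order of growth can be improved. Every total relation has a classical protocol of cost $n$. Also, a $\QII$-protocol of cost $q$ can be simulated, up to a small constant error, with $2^{O(q)}$ bits: Alice describes her density matrix, and Bob does the rest. Linear classical hardness thus forces $q\in\Omega(\log n)$.

By Theorem~\ref{t:q2} and Lemma~\ref{l:spread}, some list $L$ both supports the quantum protocol and satisfies the hypothesis of Theorem~\ref{t:r2}. Let $\CTR=\CTR_L$ for such a list.

\begin{corollary}\label{c:main2}
The relation $\CTR$ is total, and an answer can be checked by reading $O(\log^2n)$ bits of each input. Moreover,
\[
\QII(\CTR)\in O(\log^2n)\qquad\text{and}\qquad\R(\CTR)\in\Omega(n).
\]
The quantum protocol errs with probability at most $1/n$ on every input. Classical protocols of cost at most $10^{-8}n$ succeed on uniformly random inputs with probability at most $1/n$.
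\end{corollary}

A fingerprint is prepared with one quantum query, and a decision tree yields a communication protocol of the same cost. So $\CTR$ is also a total search problem, with certificates of size $O(\log^2n)$, that takes $O(\log n)$ non-adaptive quantum queries but $\Omega(n)$ randomised ones.

Both separations use new relations, and we have not determined the complexity of $\GHR$ itself. The following questions also remain open.
\begin{itemize}
\item Can the list $L$ be made explicit, so that the referee and the verifier run in poly-logarithmic time?
\item Is there a verifiable total relation with $\QII$-complexity $O(\log n)$ and $\R$-complexity $\Omega(n)$?
\item Does some partial \emph{function} have an efficient $\QII$-protocol but no efficient classical two-way protocol? Our methods do not settle this, nor its one-way version, which was raised in~\cite{G19}.
\end{itemize}

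\end{document}
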